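\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newcommand{\F}{\mathbb{F}}

\title{On Cycle Double Covers of Infinite Graphs\\ with at Most Two Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
OpenAI proved in \cite{openai} that every finite bridgeless graph has a family of cycles covering each edge exactly twice. For infinite graphs, with the cycles still required to be finite, this is an open problem. Thomassen showed in \cite{thomassen} that one can cover each edge at least once and at most seven times. We prove that a double cover exists in every connected bridgeless graph, of any cardinality, in which no finite set of edges separates three infinite components. This includes all the locally finite ones with at most two ends. In the locally finite case we also allow any number of further ends of edge-degree at most three.
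\end{abstract}

\section{Introduction}

A \emph{cycle double cover} of a graph is a family of finite cycles such that every edge lies in exactly two members. The long-standing conjecture of Szekeres and Seymour about these covers has recently become a theorem:

\begin{thm}[OpenAI, \cite{openai}; see also \cite{oum}]\label{finite}
Every finite bridgeless graph has a cycle double cover.
\end{thm}

It is open whether the word ``finite'' can be omitted. By a decomposition theorem of Laviolette \cite{laviolette}, the question reduces to countable graphs. Thomassen \cite{thomassen} proved that every bridgeless graph has a family of cycles covering each edge between one and seven times. Our main result answers the question under a restriction on how the graph branches at infinity.

\begin{thm}\label{main}
Let $G$ be a connected bridgeless graph. Suppose that for every finite $F\subseteq E(G)$, at most two components of $G-F$ have infinitely many edges. Then $G$ has a cycle double cover.
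\end{thm}

For a locally finite graph the hypothesis says that there are at most two ends. In this case ends of small degree need not be counted.

\begin{thm}\label{narrow}
Every connected bridgeless locally finite graph with at most two ends of edge-degree greater than three has a cycle double cover.
\end{thm}

We do not settle the problem for all graphs. In particular, the case of three or more ends of large degree is left open here.

Bruhn, Diestel and Stein \cite{bds} showed how covering results pass from finite to locally finite graphs when infinite topological circles are admitted. For finite cycles, the closest earlier work is that of Javaheri \cite{javaheri} on planar graphs. He obtains double covers of the connected bridgeless locally finite graphs that have a $2$-basis and finitely many ends.

The obstacle to using Theorem \ref{finite} directly is that a limit of cycles may be a double ray. We therefore cut the graph into finite parts along a system of cycles, and in each part we need a double cover containing one prescribed cycle (Lemma \ref{strong}). This finite statement is the subcubic case of the strong cycle double cover conjecture (see \cite{goddyn}). Ulyanov \cite{ulyanov} proved it for dominating cycles. We know of no published proof for arbitrary cycles, so we include one. It combines Ulyanov's parity argument, a contraction lemma of Catlin \cite{catlin} and Tutte's method of finding non-separating cycles \cite{tutte}. As in \cite{openai}, covers are encoded by pairs of colours whose sums form a flow. The successive contraction of cycles into a root goes back to Seymour \cite{seymour}.

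Apart from standard facts about ends, the paper relies on three quoted results, all stated in Section \ref{tools}. Theorem \ref{finite} is not used.

\section{Notation}

Graphs may have loops and parallel edges. A \textbf{cycle} is a finite connected $2$-regular subgraph. For a vertex set $X$, let $\delta(X)$ be the set of edges with exactly one endpoint in $X$, and let $d(X):=|\delta(X)|$. A \textbf{bond} is a minimal nonempty cut. A \textbf{fragment} of a subgraph $\Sigma$ is either an edge outside $\Sigma$ with both endpoints in $\Sigma$, or a component of $G-V(\Sigma)$ together with its edges to $\Sigma$. Its vertices in $\Sigma$ are its \textbf{attachments}.

Let $G$ be connected and locally finite. An end \textbf{lives} in a set $X$ with finite $d(X)$ if its rays have tails in $X$. The ends living in such an $X$ form an open and compact subset of the end space, and if there are none, then $X$ is finite. An end has edge-degree at most three, or is \textbf{narrow}, if for every finite $S\subseteq V(G)$ it lives in some $X\subseteq V(G)\setminus S$ with $d(X)\leq 3$.

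We write $\F$ for the field with four elements and put $\F^*:=\F\setminus\{0\}$. Every permutation of $\F$ fixing $0$ is additive. \textbf{Colours} are taken from an infinite set containing $\F$. An assignment of sets of colours to edges is \textbf{even} on a finite edge set if each colour occurs on an even number of its elements. It is even at a vertex $v$ if it is even on $\delta(\{v\})$. A \textbf{bicolouring} assigns two distinct colours to each edge and is even at every vertex. If every colour of a bicolouring is used finitely often, then splitting the colour classes into cycles gives a cycle double cover.

\section{Decompositions, flows and basic facts}\label{tools}

We begin with the quoted results. A proof of the first by elementary submodels is in \cite[Theorem 6.3]{soukup}.

\begin{prop}[Laviolette, \cite{laviolette}]\label{lav}
Every graph $G$ is an edge-disjoint union of countable connected subgraphs $K$ such that every finite bond of $K$ is a bond of $G$.
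\end{prop}

\begin{prop}[Georgakopoulos, \cite{georgakopoulos}; see also \cite{gh}]\label{devour}
If a connected locally finite graph with one end has two disjoint rays, then it has two disjoint rays with the same initial vertices whose union meets every ray.
\end{prop}

\begin{prop}[Ulyanov, {\cite[Section 5]{ulyanov}}]\label{parity}
For distinct $i,h\in\{1,\dots,n\}$ let $\beta_{ih}\colon\F\times\F\to\{0,1\}\subseteq\F$ be additive in each variable, with $\beta_{ih}(a,b)=\beta_{hi}(b,a)$. Then there are $x_1,\dots,x_n\in\F^*$ such that $\sum_{h\neq i}\beta_{ih}(x_i,x_h)=0$ for every $i$.
\end{prop}

In the rest of this section graphs are finite and may have \textbf{free edges}, that is, edges with only one endpoint. Free edges at $X$ belong to $\delta(X)$. We obtain $\Gamma^+$ from $\Gamma$ by attaching all free edges to one new vertex $r$. A \textbf{flow} assigns elements of $\F^*$ to the edges so that the sum at each vertex is zero, loops being counted twice. The graphs $\Gamma$ and $\Gamma^+$ have the same flows.

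For distinct $a,b\in\F^*$, the edges with flow value $a$ or $b$ have even degree at every vertex. To see this, apply the additive map $\F\to\{0,1\}$ with kernel $\{0,a+b\}$. Adding $a+b$ along a trail of such edges interchanges $a$ and $b$ on it.

\begin{prop}[Catlin, \cite{catlin}]\label{contract}
If $C$ is a cycle of length at most four in $\Gamma$ and $\Gamma/E(C)$ has a flow, then so does $\Gamma$.
\end{prop}

\begin{proof}
Extend the flow to $E(C)$ by elements of $\F$ so that all vertex sums vanish. We may add any constant on $E(C)$, so we are done unless all four elements of $\F$ occur on $C$. In that case the edges outside $C$ contribute sums $a,b,a,b$ at the consecutive vertices of $C$, with distinct $a,b\in\F^*$. The edges outside $C$ with value $a$ or $b$ then have odd degree exactly at these four vertices. Hence they contain a path between two of them. After adding $a+b$ along this path, the four sums no longer alternate between two distinct values, and the extension succeeds.
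\end{proof}

A \textbf{piece} is a nonempty connected graph $H$ in which every vertex has degree three, counting free edges, and $d(X)\geq2$ for every nonempty $X\subseteq V(H)$. If $X$ induces a connected subgraph of a piece, then this subgraph is again a piece, with $\delta(X)$ as its set of free edges. We call it the piece $X$.

A \textbf{pattern} is an assignment of two-element subsets of $\F$ to the free edges which is even on the set of free edges. Let $\varphi$ map the free edges of $H$ to $\F^*$ with total sum zero. We call $\varphi$ \textbf{good} for $H$ if every pattern in which the two colours of each free edge $e$ add up to $\varphi(e)$ extends to a bicolouring of $H$. The extension may use colours outside $\F$. Goodness is preserved by permutations of $\F^*$. For a piece with one vertex every such $\varphi$ is good.

The only subsets of $\F$ with even size and sum zero are $\varnothing$ and $\F$. This gives the following fact.
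\begin{itemize}
\item[$(*)$] If the elements in a list of two-element subsets of $\F$ add up to zero, then the four colours occur in the list with the same parity.
\end{itemize}

\begin{prop}\label{glue}
Let the vertex set of a piece $H$ be partitioned into pieces $X_1,\dots,X_n$. Suppose that $f\colon\bigcup_i\delta(X_i)\to\F^*$ restricts to a good function for each $X_i$. Then it restricts to a good function for $H$.
\end{prop}

\begin{proof}
The values on the free edges clearly add up to zero. Take a pattern with these sums, and give every edge $e$ between different parts any pair in $\F$ with sum $f(e)$. By $(*)$, on each $\delta(X_i)$ either all four colours are even or all are odd. The number of odd parts is even, because the pattern is even. Join the odd parts in pairs by paths in the connected graph obtained by contracting the parts. Along each path in turn, replace every pair of colours by its complement in $\F$. This preserves the sums and makes all parts even. Now extend inside each part.
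\end{proof}

The next proof follows the computation in \cite{ulyanov}.

\begin{prop}\label{around}
Let $D$ be a cycle in a subcubic graph $K$ without free edges. Suppose that every component of $K-V(D)$, with its edges to $D$ regarded as free, is a piece that has a good function. Then we can assign one colour to each edge of $D$ and two colours to every other edge so that the assignment is even at every vertex.
\end{prop}

\begin{proof}
Let $B_1,\dots,B_n$ be the fragments of $D$, and let $y_1,\dots,y_N$ be their attachments in cyclic order. Let $I_i$ be the set of indices belonging to $B_i$. Fix a good function for each component and give every chord the value $1$. Write $\varphi_j$ for the resulting value of the edge outside $D$ at $y_j$.

For $x_1,\dots,x_n\in\F^*$, put $g_j:=x_i\varphi_j$ for $j\in I_i$, and $c_j:=g_1+\dots+g_j$. Then $\sum_{j\in I_i}g_j=0$ for every $i$, so $c_N=c_0=0$. Give colour $c_j$ to the segment of $D$ following $y_j$, and give the pair $\{c_{j-1},c_j\}$ to the third edge at $y_j$. It suffices to choose the $x_i$ so that, for each $i$, every colour occurs in an even number of the pairs with $j\in I_i$. Then both ends of a chord receive the same pair, and goodness lets us colour the components. By $(*)$ we need only check the colour $0$.

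Put $\langle a,b\rangle:=ab^2+a^2b$. This form is symmetric and additive in each variable. It equals $1$ for distinct $a,b\in\F^*$ and $0$ otherwise. Thus $0\in\{c_{j-1},c_j\}$ if and only if $\langle c_{j-1},g_j\rangle=0$, and the parity to be checked is
\[
\sum_{j\in I_i}\Bigl(1+\sum_{l\in I_i,\ l<j}\langle g_l,g_j\rangle\Bigr)+\sum_{h\neq i}\beta_{ih}(x_i,x_h),
\qquad
\beta_{ih}(x_i,x_h):=\sum_{\substack{j\in I_i,\ l\in I_h\\ l<j}}\langle g_l,g_j\rangle .
\]
The first sum is the parity we would get if $B_i$ were the only fragment. It is zero, since the pairs would then be the consecutive pairs of a closed sequence of colours. Moreover,
\[
\beta_{ih}(x_i,x_h)+\beta_{hi}(x_h,x_i)=\Bigl\langle\sum_{l\in I_h}g_l,\sum_{j\in I_i}g_j\Bigr\rangle=0 .
\]
So Proposition \ref{parity} provides the required $x_i$.
\end{proof}

\section{Proof of the main results}

Both theorems rest on the following lemma. We first derive them from it and prove it afterwards.

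\begin{lem}\label{strong}
Every cycle of a finite connected bridgeless subcubic graph belongs to a cycle double cover of that graph.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to countable graphs. Let $K$ be one of the subgraphs given by Proposition \ref{lav}. It is bridgeless, because a bridge is a bond of size one. Let $F\subseteq E(K)$ be finite. Any two components of $K-F$ are separated by a bond of $K$ contained in $F$. This is also a bond of $G$, and its two sides in $K$ lie in different sides in $G$. Hence the two components lie in different components of $G-F$, so $K$ inherits the hypothesis. Covers of the graphs $K$ together cover $G$. We may therefore assume that $G$ is countable and has an edge.

Next we reduce to subcubic graphs. Replace each vertex of finite degree $k$ by a cycle of length $k$, attaching one of its edges at each new vertex. Replace each vertex of infinite degree by a one-way infinite ladder in which every edge of one side is subdivided, attaching one edge at each subdividing vertex. The resulting graph $G'$ is connected, bridgeless and subcubic. A cycle of $G'$ meets $E(G)$ in a finite edge set with even degrees in $G$, so a cycle double cover of $G'$ yields one of $G$.

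To see that $G'$ has at most two ends, let $F'\subseteq E(G')$ be finite. Let $F$ consist of $F'\cap E(G)$ and the edges of $G$ attached to finite components of $L-F'$, where $L$ runs over the replacing cycles and ladders that meet $F'$. Then $F$ is finite, and the edges of any one component of $G-F$ lie in one component of $G'-F'$. Every infinite component of $G'-F'$ contains infinitely many edges of $G$, and $G-F$ has finitely many components. Hence $G'-F'$ has at most two infinite components.

From now on $G$ is subcubic. By Lemma \ref{strong} we may assume it infinite, so it is $2$-connected and has one or two ends.

\smallskip
\emph{Two rails.} If $G$ has one end, Menger's theorem and K\H{o}nig's lemma give disjoint rays $P,Q$ starting at the endpoints of an edge $p_0q_0$. By Proposition \ref{devour} we may assume that $P\cup Q$ meets every ray.

If $G$ has two ends, the same two results give disjoint double rays $P,Q$ between them, which we direct from the first end to the second. Delete a finite vertex set that separates the ends and meets each of $P,Q$ in a subpath. Applying Proposition \ref{devour} to the tails in each of the two infinite components, we may again assume that $P\cup Q$ meets every ray.

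In both cases we call $P$ and $Q$ the rails. All fragments of $P\cup Q$ are finite. Given a vertex on each rail, only finitely many fragments have attachments both before and after these vertices. Indeed, the part before them is either finite or separated from the part after them by a finite set.

\smallskip
\emph{Rungs.} In each end there are infinitely many disjoint $P$--$Q$ paths. Thus there are fragments attached to both rails arbitrarily far out. Choose such fragments $B_n$, with $n\in\mathbb Z$ in the two-ended case, and with $n\geq0$ and $B_0=p_0q_0$ in the one-ended case. Let $W_n$ be the union of $B_n$ and the minimal subpaths of $P$ and $Q$ containing its attachments. We choose the $B_n$ so far apart that the $W_n$ are disjoint, occur in their natural order on both rails, and no fragment meets two of them.

Suppose that $B_n$ has more than two attachments. Take two that are consecutive among its attachments on one rail, say $P$. Replace the segment of $P$ between them by a path through the interior of $B_n$. All attachments of $B_n$ stay on the rails. Choose an edge of $B_n$ incident with $Q$. The new fragment containing this edge is a proper subgraph of $B_n$, and it is attached to both rails because the interior of $B_n$ is connected. Call this fragment $B_n$ and repeat. After finitely many steps $B_n$ has just two attachments, $p_n\in P$ and $q_n\in Q$.

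Do this for every $n$. The changes stay inside $W_n$, and the endpoints of its two rail segments stay on the rails. Consequently each new component of $G-V(P\cup Q)$ lies in one old fragment, or in the union of one $W_n$ and the old fragments meeting it. So all fragments are still finite.

Let $S_n$ be the union of the rail segments from $p_n$ to $p_{n+1}$ and from $q_n$ to $q_{n+1}$. Only finitely many fragments have attachments on both sides of a given pair $p_n,q_n$. Keeping $B_0$ and passing to a subsequence, we may therefore assume that no fragment has attachments in both $S_i$ and $S_j$ when $|i-j|\geq2$. Fix a $p_n$--$q_n$ path $R_n$ in $B_n$, and put $\Sigma:=P\cup Q\cup\bigcup_nR_n$.

\smallskip
\emph{The finite parts.} Define cycles
\[
C_n:=R_{n-1}\cup S_{n-1}\cup S_n\cup R_{n+1}.
\]
In the one-ended case this applies to $n\geq1$, and we add $C_0:=R_0\cup S_0\cup R_1$. Every edge of $\Sigma$ lies on exactly two of these cycles. Every fragment of $\Sigma$ is finite and has all its attachments on a single $C_n$. Assign it to one such $n$, and let $G_n$ be the union of $C_n$ and the fragments assigned to $n$.

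The graph $G_n$ is finite, connected and subcubic. It is also bridgeless, since a set of its vertices disjoint from $C_n$ has the same boundary in $G_n$ as in $G$. By Lemma \ref{strong} it has a cycle double cover containing $C_n$. Remove one copy of $C_n$ from this cover. The remaining cycles cover $C_n$ once and the other edges of $G_n$ twice. Taken over all $n$, they form a cycle double cover of $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{narrow}]
Replacing vertices by cycles preserves the ends and keeps narrow ends narrow, so we may assume that $G$ is subcubic. Call a nonempty $X\subsetneq V(G)$ \emph{small} if $d(X)\leq3$ and only narrow ends live in $X$. A small set induces a connected subgraph, because $G$ is bridgeless. Each narrow end lives in a small set avoiding any given finite set. To see this, first enlarge the finite set so that it separates this end from those that are not narrow.

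We need an uncrossing observation.
\begin{itemize}
\item[$(**)$] If countably many small sets cover each vertex finitely often, then they can be shrunk to pairwise disjoint sets, each small or empty, with the same union.
\end{itemize}
Indeed, $d(X\setminus Y)+d(Y\setminus X)\leq d(X)+d(Y)$. So one of two intersecting small sets can be replaced by its difference with the other. This reduces the number of intersecting pairs and proves $(**)$ for finite families. In general, apply this to the initial segments of the family and take a pointwise convergent subsequence. Disjointness and the bound on $d$ pass to the limit. So does the union, since each vertex has only finitely many sets to choose from.

Let $T_1\subseteq T_2\subseteq\cdots$ be finite sets exhausting $V(G)$. Put $U_0:=V(G)$, and let $U_n$ be the union of the components of $G-T_n$ in which a non-narrow end lives. For each $n\geq1$, cover the ends living in $U_{n-1}\setminus U_n$ by finitely many small sets avoiding $T_n$, each containing such an end. By connectedness these sets lie in $U_{n-1}$. Apply $(**)$ to all the chosen sets, and contract each resulting small set to a vertex. We obtain a connected bridgeless subcubic graph $G_0$.

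The set $V(G)\setminus U_n$ meets only finitely many contracted sets, and they contain all but finitely many of its vertices. So its image in $G_0$ is finite. If $F\subseteq E(G_0)$ is finite, then a component of $G-F$ in which only narrow ends live misses $U_n$ for large $n$, and therefore has finite image. Thus Theorem \ref{main} applies to $G_0$. It gives a bicolouring of $G_0$ with finite colour classes.

It remains to extend an even assignment of pairs on $\delta(X)$ into a small set $X$, using each colour finitely often. The new colours will be different for different contracted sets.

Fix a colour $\alpha$ on $\delta(X)$ and a finite vertex set $T$. Join the two edges of colour $\alpha$ by a path in $X$. Cover the ends living in $X$ by finitely many small sets $Y_j\subseteq X$ avoiding this path and $T$. By $(**)$ we may take them disjoint. Contract $V(G)\setminus X$ and each $Y_j$. The result is finite, connected, bridgeless and subcubic, and the path closes to a cycle $C$ in it. Take a cycle double cover containing $C$.

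The vertex representing $V(G)\setminus X$ has degree two or three, so an even assignment of pairs at it is unique up to renaming colours. We can therefore give the cycles through it the prescribed colours, with $C$ receiving $\alpha$. Give all other cycles new colours. We have now coloured finitely many further edges, the assignment is even on each $\delta(Y_j)$, and $\alpha$ occurs on none of these cuts.

Repeat this in rounds, numbering the colours in their order of appearance. In round $n$, treat each remaining set with $\alpha$ the least colour on its boundary and $T=T_n$. Every edge is eventually coloured. The least colour on the remaining boundaries increases in each round, so every colour is used finitely often.
\end{proof}

The proof of Lemma \ref{strong} needs one more fact about finite graphs. A subgraph or vertex set \emph{meets} an edge if it contains an endpoint of it.

\begin{prop}\label{marks}
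Let $K$ be a finite connected loopless cubic graph in which a matching of at least two edges is marked. Suppose that $X$ spans at least two marked edges whenever
\begin{equation}\label{side}
|X|\geq2,\qquad d(X)\leq3,\qquad K-X\text{ is nonempty and connected.}
\end{equation}
Then $K$ has a cycle $D$ which contains at most one marked edge and meets at least two, such that one component of $K-V(D)$ meets all marked edges not on $D$.
\end{prop}

\begin{proof}
The complement of a non-cutvertex satisfies \eqref{side}, so there is a minimal set $X_0$ satisfying it. By hypothesis $|X_0|\geq4$. Also $d(X_0)=3$, for otherwise we could remove from $X_0$ an endpoint of an edge of $\delta(X_0)$.

No $Y\subsetneq X_0$ has $|Y|\geq2$ and $d(Y)\leq3$. Otherwise $K-Y$ is disconnected by minimality. Then the complement of its component containing $K-X_0$ is a subset of $X_0$ satisfying \eqref{side} with at most two boundary edges, which is impossible.

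Contract $K-X_0$ to a vertex $m$. Call a set of vertices \emph{lonely} if it avoids $m$, meets exactly one marked edge, and contains both endpoints of that edge. The contracted graph has the following properties.
\begin{itemize}
\item It is cubic and $3$-edge-connected.
\item It has at least two marked edges, and each vertex other than $m$ is incident with at most one.
\item It has no lonely set $X$ with $d(X)=3$.
\end{itemize}
Call any graph with a vertex $m$ and these properties \emph{admissible}. Such a graph has at least four vertices and is simple. It suffices to show that every admissible graph has a cycle as required which avoids $m$, with the component in question containing $m$.

Let $K$ now denote a smallest counterexample to this statement. Then $K$ contains no subdivision of a smaller admissible graph with the same $m$ and the same marked edges, these being unsubdivided. Indeed, a suitable cycle of the smaller graph would be suitable in $K$.

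\smallskip
(a) \emph{Every cut of size three has a side with one vertex.}

Suppose not, and let $X$ be the side avoiding $m$. Both sides are connected. If $X$ meets two marked edges, contract the other side into $m$. The result is admissible, and its cycle works in $K$. Otherwise, since $X$ is not lonely, at most one vertex of $X$ is incident with a marked edge. Let $x$ be this vertex, or any vertex of $X$ if there is none. Three edge-disjoint paths from $x$ out of $X$ give a forbidden subdivision of the admissible graph $K/X$.

\smallskip
(b) \emph{No lonely set $X$ has $d(X)=4$ and $|X|\geq3$.}

Suppose that $X$ does, and let $uu'$ be its marked edge. By (a) and Menger's theorem, there are four edge-disjoint paths from $\{u,u'\}$ out of $X$, two from each vertex. Replace the rest of $X$ by these paths and suppress their inner vertices to obtain $K'$.

Suppose first that some vertex $y\notin X$ is joined twice to $u$, or twice to $u'$, in $K'$. Applying (a) to $X\cup\{y\}$ shows that exactly two vertices lie outside $X$. They are $m$ and a vertex $z$, and $mz$ must be marked. After relabelling, $z$ is joined twice to $u$ and $m$ twice to $u'$. The two $z$--$u$ paths form a suitable cycle in $K$, a contradiction.

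Otherwise $K'$ is $3$-edge-connected. Its cuts not containing $uu'$ correspond to cuts of $K$. For nonempty $Y\subseteq V(K)\setminus X$, the set $Y\cup\{u\}$ has fewer than three boundary edges only if $d(Y)=3$ and $u$ has two edges to $Y$. By (a) this forces $|Y|=1$, the case just excluded. Finally, the boundary of a lonely set of $K'$ cannot contain $uu'$, so it corresponds to the boundary of a lonely set of $K$. Hence $K'$ is admissible, a contradiction.

\smallskip
(c) \emph{Every edge of $K-m$ has an endpoint incident with a marked edge.}

Suppose that $xy$ does not. Delete it and suppress $x$ and $y$ to obtain $K'$. For nonempty $Y\subseteq V(K')\setminus\{m\}$, form $Y_1$ by adding $x$ if both its neighbours other than $y$ lie in $Y$, and likewise for $y$. The size of $\delta_K(Y_1)\setminus\{xy\}$ is $d_{K'}(Y)$.

If $d_{K'}(Y)\leq2$, then by (a) one side of $\delta_K(Y_1)$ is $\{x\}$ or $\{y\}$. This is impossible, as both sides contain vertices of $K'$. If $Y$ is lonely and $d_{K'}(Y)=3$, then $Y_1$ is lonely, $|Y_1|\geq3$ and $d_K(Y_1)\leq4$. This contradicts admissibility or (b). So $K'$ is admissible, again a contradiction.

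\smallskip
It follows that every cycle $D$ of $K-m$ meets at least two marked edges. Otherwise (c) bounds its length by four. If the length is four, a marked chord gives $d(V(D))\leq2$. If it is three, then (a) gives $V(D)=V(K)\setminus\{m\}$, so $D$ meets all marked edges.

Call a cycle \emph{cheap} if it contains at most one marked edge. There is a cheap cycle in $K-m$. Indeed, the unmarked edges of $K-m$ form a spanning subgraph with no isolated vertex and at most three leaves. If it has no cycle, it is a tree. Since $K-m$ has minimum degree at least two, some marked edge then closes a cheap cycle.

Choose a cheap cycle $D$ in $K-m$ for which the component $R$ of $K-V(D)$ containing $m$ is as large as possible. We finish by showing that $K-R=D$.

Let $N$ be the set of vertices of $D$ with a neighbour in $R$. By maximality, every cheap cycle in $K-R$ contains $N$. Let $L$ be the spanning subgraph of $K-R$ formed by the unmarked edges. Its vertices outside $N$ have degree at least two. A vertex of $N$ has degree two in $L$, unless it is an endpoint of a marked edge on $D$, in which case it has degree one.

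If $L$ is a forest, it is therefore a spanning path whose endpoints lie in $N$ and are joined by the marked edge of $D$. Any other marked edge of $K-R$ would close a cheap cycle avoiding these endpoints. Thus $K-R=D$.

If $L$ contains a cycle, we may take it to be $D$ without changing $R$ or $N$. No path in $K-R$ with at most one marked edge joins different components of $D-N$ while having no inner vertex on $D$. Such a path and an arc of $D$ would form a cheap cycle missing a vertex of $N$.

Suppose that $L-N$ has a component $T$. It is a tree, so by the degree bound it has an edge to $N$. This edge lies on $D$. Hence $T$ contains a component of $D-N$, and by the preceding paragraph it contains only one. Thus exactly two edges join $T$ to $N$. As $d(V(T))\geq3$, a marked edge joins $T$ to another component of $L-N$. This gives a path of the forbidden kind. So $V(L)=N$, and again $K-R=D$.
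\end{proof}

\begin{proof}[Proof of Lemma \ref{strong}]
Suppress the vertices of degree two outside the given cycle. The components outside the cycle are then pieces. By Proposition \ref{around}, it is enough to show that every piece has a good function.

We prove a stronger statement. A \textbf{model} of a piece $H$ is a finite graph $\Gamma$, with the same free edges and arbitrary degrees, such that $\Gamma$ has a flow and every flow of $\Gamma$ restricts to a good function for $H$. We show that every piece has a model.

Let $H$ be a counterexample with the fewest vertices. Call a vertex incident with a free edge a \emph{terminal}.

\begin{claim}\label{far}
No vertex has two free edges, and any two terminals have distance at least three.
\end{claim}

\begin{proof}
Otherwise $H^+$ has a cycle $C$ of length at most four through $r$. Put $A:=V(C)\setminus\{r\}$, and obtain $\Gamma$ from $H$ by replacing each component of $H-A$ by a model $\Gamma_i$. Contracting $C$ in $\Gamma^+$ gives the graphs $\Gamma_i^+$ glued at one vertex, possibly with loops. So $\Gamma$ has a flow by Proposition \ref{contract}. By Proposition \ref{glue} it is a model of $H$.
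\end{proof}

In the next two claims we replace a set $X$ by something smaller, obtaining a piece $H'$ such that every bicolouring of $H'$ extends into $X$. A model of $H'$ is then a model of $H$, a contradiction. Note that an even assignment of pairs to $\delta(X)$ with at most four colours becomes a pattern after renaming colours.

\begin{claim}\label{three}
Every $X\subsetneq V(H)$ with $|X|\geq2$ has $d(X)\geq4$.
\end{claim}

\begin{proof}
If $d(X)\leq3$, then $X$ is connected, so it is a smaller piece and has a good function. Up to permutations of $\F^*$, there is only one function from $\delta(X)$ to $\F^*$ with sum zero. Hence all such functions are good. Replace $X$ by a vertex if $d(X)=3$, and by an edge if $d(X)=2$. A bicolouring of the resulting piece uses at most three colours on $\delta(X)$, and so it extends into $X$.
\end{proof}

\begin{claim}\label{four}
There is no $X\subsetneq V(H)$ with $|X|\geq3$ and $d(X)=4$ such that $X$ and $H-X$ are connected and $\delta(X)$ contains at most one free edge of $H$.
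\end{claim}

\begin{proof}
Take a flow in a model of $X$. Its four values on $\delta(X)$ lie in a two-element set $\{a,b\}\subseteq\F^*$. Some trail of edges with values in $\{a,b\}$ joins two edges of $\delta(X)$. Call these $e_1,e_2$, and call the other two $e_3,e_4$. Adding $a+b$ along the trail gives a second good function. There are two cases.

\emph{The values on $e_1,e_2$ are equal.} One of the two good functions is constant, and the other has the form $(x,x,y,y)$ with $x\neq y$. So every function $\varphi$ with sum zero and $\varphi(e_1)=\varphi(e_2)$ is good. Form $H'$ by deleting $X$ and joining $e_1$ to $e_2$ and $e_3$ to $e_4$. A bicolouring of $H'$ uses at most four colours on the two new edges, and hence extends into $X$.

The graph $H'$ is connected. Suppose that $d_{H'}(Y)\leq1$ for some nonempty $Y$. If $Y$ spans neither or both of the new edges, then $d_{H'}(Y)$ equals $d_H(Y)$ or $d_H(X\cup Y)$, which is impossible. So it spans exactly one, and $d_H(Y)\leq3$. By Claim \ref{three}, $Y$ is a single vertex. Then $d_H(X\cup Y)\leq3$, so $X\cup Y=V(H)$. But now three edges of $\delta(X)$ end in $Y$, which gives $d_H(V(H))=1$. This contradiction shows that $H'$ is a piece.

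\emph{The values on $e_1,e_2$ differ.} Up to interchanging $a$ and $b$, the two good functions are $(a,b,a,b)$ and $(b,a,a,b)$. So every $\varphi$ with sum zero and $\varphi(e_1)\neq\varphi(e_2)$ is good. Form $H'$ by replacing $X$ with two adjacent vertices, one incident with $e_1,e_2$ and the other with $e_3,e_4$. A bicolouring of $H'$ uses at most four colours at these vertices. The pairs on $e_1$ and $e_2$ share exactly one colour, so after renaming they have different sums. Hence the bicolouring extends into $X$.

Again $H'$ is connected. A nonempty $Y$ with $d_{H'}(Y)\leq1$ would contain exactly one new vertex $x$, and then $d_H(Y\setminus\{x\})=2$. This contradicts Claim \ref{three}, so $H'$ is a piece.
\end{proof}

Delete the free edges of $H$, suppress the terminals, and mark the edges so created. By Claims \ref{far} and \ref{three}, the result is a connected loopless cubic graph $K$ whose marked edges form a matching of size at least two.

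Suppose that $X\subseteq V(K)$ satisfies \eqref{side} and spans $k\leq1$ marked edges. Let $X'$ be $X$ together with the terminals on these edges. Then $d_H(X')=d_K(X)+k$, so Claim \ref{three} gives $d_H(X')=4$ and $k=1$. It also shows that $X'$ is connected. Since $H-X'$ is connected, this contradicts Claim \ref{four}.

Thus Proposition \ref{marks} applies. It gives a cycle $D$ in $H$, a component $J$ of $H-V(D)$ and distinct terminals $v,w$ with the following properties:
\begin{itemize}
\item all terminals other than $w$ lie in $J$;
\item $v$ has a neighbour on $D$;
\item either $w$ lies on $D$, or it lies in $J$ and has a neighbour on $D$.
\end{itemize}
Construct $\Gamma$ from $H$ as follows. Delete all fragments of $D$ except the one belonging to $J$, keeping the free edge at $w$. Contract $D$ to a vertex $z$. Replace every component of $J-\{v,w\}$ by a model. We show that $\Gamma$ is a model of $H$.

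The graph $\Gamma^+$ contains the cycle $rvzw$ or the cycle $rvz$. As in Claim \ref{far}, contracting it leaves a graph with a flow, so $\Gamma$ has a flow by Proposition \ref{contract}.

Let $f$ be any flow of $\Gamma$, and take a pattern for $H$ whose sums are given by $f$. By Proposition \ref{glue}, the restriction of $f$ to $\delta(J)$ is good for $J$. Extend $f$ by zero to the deleted edges. Since its sum at $z$ is zero, there is a function $c\colon E(D)\to\F$ such that at each vertex of $D$ the two values of $c$ add up to the value of $f$ on the third edge. If this third edge is in $\Gamma$, give it the pair formed by those two values.

We may add any constant to $c$. If $w$ lies on $D$, we use this freedom to give its free edge the prescribed pair. The pairs just assigned are even on the set of edges at $z$, and the given pattern is even on the free edges of $H$. The symmetric difference of these two sets is $\delta(J)$. We have therefore obtained a pattern for $J$, and it extends to a bicolouring of $J$.

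At this point the assignment is even at every vertex. Each edge of $D$ has one colour, the edges of the deleted fragments have none, and all other edges have two. The components inside the deleted fragments are smaller pieces, so they have good functions. Apply Proposition \ref{around}, with entirely new colours, to the union of $D$ and these fragments. The two assignments together form a bicolouring of $H$ extending the given pattern. Thus $\Gamma$ is a model of $H$, contrary to the choice of $H$.
\end{proof}

\end{document}
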